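\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\def\K{K\"ahler }
\def\KR{K\"ahler-Ricci }
\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}
\def\BK{\mathrm{BK}}
\def\tr{\operatorname{tr}}
\def\p{\partial}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\e{\epsilon}
\def\wt{\widetilde}
\def\C{\mathbb{C}}
\def\cC{\mathcal{C}}
\def\cQ{\mathcal{Q}}
\def\fM{\mathfrak{M}}

\begin{document}
\title[K\"ahler-Ricci flows without noncollapsing]{K\"ahler-Ricci flows with nonnegative bisectional curvature and no noncollapsing assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete noncompact \K metric with nonnegative bisectional curvature is the initial value of a complete \KR flow with nonnegative bisectional curvature. The metric may be collapsed and its curvature may be unbounded. The flow is unique among all complete solutions. Its existence time is determined by the rational curves in the manifold, and is infinite if there are none. This removes the noncollapsing assumption from the existence theorem of Lee-Tam. Assuming the recently announced solution of Yau's uniformization conjecture for strictly positive curvature, we deduce that the universal cover is biholomorphic to the product of $\C^k$ and a compact Hermitian symmetric space.
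\end{abstract}
\maketitle

\section{introduction}

Let $(M^n,g_0)$ be a connected complete noncompact \K manifold of complex dimension $n$ with \K form $\omega_0$. We study the \KR flow
\begin{equation}\label{e-krf}
\frac{\p\omega}{\p t}=-\Ric(\omega),\qquad \omega(0)=\omega_0 .
\end{equation}
Solutions are smooth up to the initial time, and a solution is called complete if each metric $g(t)$ is complete. We write $\BK\ge -k$ if $R(X,\bar X,Y,\bar Y)\ge -k|X|^2|Y|^2$ for all $(1,0)$ vectors $X,Y$. Distances and balls of $g(t)$ are denoted by $d_t$ and $B_t$.

Using the Chern-Ricci flow, Lee-Tam \cite{LT} obtained the following.

\begin{thm}\label{t-LT}
Suppose $\BK(g_0)\ge0$ and all unit balls have volume at least $v_0>0$. Then \eqref{e-krf} has a complete solution on $M\times[0,S]$ with $\BK\ge0$ and $|\Rm|\le a/t$, where $S,a>0$ depend only on $n,v_0$.
\end{thm}

Together with Chau-Tam \cite{CT}, this gave a new proof of Liu's theorem \cite{Liu2} that $M\cong\C^n$ when $\BK\ge0$ and the volume growth is maximal. The curvature condition was later weakened in \cite{LT2}, still for noncollapsed metrics. Under the stronger condition of nonnegative complex sectional curvature, Cabezas-Rivas and Wilking \cite{CW} proved short time existence without any volume bound, by means of a convex exhaustion.

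A recent preprint of OpenAI \cite{OAI} announces a proof of Yau's uniformization conjecture for \emph{strictly positive} bisectional curvature. Under that hypothesis it constructs a solution of \eqref{e-krf} for all time, and uses holomorphic discs in the cotangent bundle to prove curvature positivity, a Harnack inequality and completeness.

Uniqueness among all complete solutions was proved by Huang-Peng \cite{HP1} under a condition which, for $\Ric(\omega_0)\ge0$, holds if $\omega_0-s\Ric(\omega_0)+\ddb u\ge\beta\omega_0$ for some $s,\beta>0$ and some bounded $u$. They also treat metrics with Ricci curvature and injectivity radius bounded below \cite{HP2}. Neither condition is assumed here.

In this work we assume only that $\BK(g_0)\ge0$. The existence time is the following number.

\begin{defn}
Let
$$
S_*=\inf_f\frac{\int_{\C P^1}f^*\omega_0}{\int_{\C P^1}f^*\Ric(\omega_0)},
$$
where $f:\C P^1\to M$ ranges over all nonconstant holomorphic maps. If there are none, let $S_*=\infty$.
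\end{defn}

\begin{thm}\label{t-main}
Let $(M^n,g_0)$ be a complete noncompact \K manifold with $\BK(g_0)\ge0$. Then $S_*>0$, and \eqref{e-krf} has a solution $g(t)$ on $M\times[0,S_*)$ with the following properties.
\begin{enumerate}
\item[(i)] Each $g(t)$ is complete and has $\BK\ge0$.
\item[(ii)] For $x_0\in M$ and $S<S_*$ there is $C$ such that on $M\times(0,S]$
$$
|\Rm|(x,t)\le \frac{C(1+d_0(x_0,x))^2}{t^{3/2}},\qquad d_0(x_0,x)\le C(1+d_t(x_0,x)).
$$
\item[(iii)] If $\wt g(t)$ is any solution of \eqref{e-krf} on $M\times[0,S]$, then $S<S_*$. If $\wt g(t)$ is complete, then $\wt g(t)=g(t)$.
\end{enumerate}
\end{thm}

By (iii), the solution of Theorem \ref{t-LT} is an initial piece of $g(t)$. When the curvature is strictly positive, existence and (i) are also asserted in \cite{OAI}, and by (iii) the two flows agree. Our proof is by a different method and does not use \cite{OAI}. We do not claim that the growth in (ii) is optimal, and we do not know whether $g(t)$ has bounded curvature for $t>0$.

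\begin{cor}\label{c-pos}
If in addition $M$ is simply connected and $g_0$ has irreducible holonomy, then $g(t)$ has strictly positive bisectional curvature for all small $t>0$.
\end{cor}

This reduces uniformization for nonnegative curvature to the strictly positive case. The next result, and only this one, depends on the unrefereed main theorem of \cite{OAI}, which is the following statement.
\begin{quote}
{\bf(Y)} A connected complete noncompact \K manifold with strictly positive bisectional curvature is biholomorphic to complex Euclidean space.
\end{quote}

\begin{cor}\label{c-unif}
Assume {\bf(Y)}. Let $(M^n,g_0)$ be a complete noncompact \K manifold with $\BK\ge0$.
\begin{enumerate}
\item[(i)] The universal cover of $M$ is biholomorphic to $\C^k\times N$, where $N$ is a Hermitian symmetric space of compact type or a point.
\item[(ii)] If $\Ric>0$ at one point, then $M$ is simply connected. If the bisectional curvature is positive at one point, then $M\cong\C^n$.
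\end{enumerate}
\end{cor}

Part (i) is the noncompact counterpart of Mok's theorem \cite{Mok}.

Let us describe the proof of Theorem \ref{t-main}. As in Hochard \cite{Ho}, Simon-Topping \cite{ST} and \cite{LT}, we extend a local flow repeatedly while its domain shrinks. In those works the curvature is controlled through the volume. We use instead a solution $u$ of the heat equation with $\ddb u\ge\Ric$, up to small errors. It plays the part of the Ricci potential in Perelman's estimates \cite{SeT}. Its initial value comes from holomorphic $n$-forms of exponential growth, which go back to Chen-Zhu \cite{CZ} and are also an input of \cite{OAI}.

A version of Liu's three circle theorem \cite{Liu1} shows that on a ball of radius $r$ the gradient of $u$ is $O(r)$, up to a power of $t$. Hence the curvature is $O(r^2)$. Each extension costs only a bounded number of curvature radii, so the boundary moves inward with speed $O(r)$. The flow therefore survives on half of the ball for a time independent of $r$.

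The paper is organized as follows. Section \ref{s-local} contains a local existence lemma and Section \ref{s-est} the a priori estimates. Uniqueness is proved in Section \ref{s-unique}, Theorem \ref{t-main} in Section \ref{s-exist}, and the corollaries in Section \ref{s-unif}. The appendices collect evolution inequalities and the three circle lemma.

We also write $g$ for the Riemannian metric, so that $\p_tg=-\Ric$. We put $\Delta=g^{i\bar j}\p_i\p_{\bar j}$, $\Box=\p_t-\Delta$ and $R=\tr_\omega\Ric$. The letter $c$ denotes positive constants depending only on $n$. Differential inequalities for nonsmooth functions are meant in the barrier sense.

\section{a local existence lemma}\label{s-local}

We consider pairs $(g(t),u(t))$ solving
\begin{equation}\label{e-pair}
\p_t\omega=-\Ric(\omega),\qquad \Box u=0,
\end{equation}
and we put
$$
\cQ=|\Rm|+|\nabla u|^2+|\nabla^2u|.
$$
We need two known results.

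\begin{enumerate}
\item[{\bf(E1)}] \cite[Theorem 4.2(ii)]{LT}. Let $h_0$ be a complete Hermitian metric on a noncompact manifold, with bounded Riemannian curvature. Suppose its Chern curvature, its torsion $T$ and $\bar\p T$ are bounded by $K$. Then the Chern-Ricci flow from $h_0$ exists on $[0,\alpha]$ and satisfies $\alpha h_0\le h(t)\le\alpha^{-1}h_0$, where $\alpha=\alpha(n,K)>0$.
\item[{\bf(E2)}] \cite{SW}, \cite[Proposition A.1]{LZ}. Let $g(t)$ be a \KR flow on a precompact ball $B_0(x,1)$, with $|\Rm|+|\nabla\Rm|\le A$ at $t=0$ and $A^{-1}g(0)\le g(t)\le Ag(0)$. Then $|\Rm|\le C(n,A)$ on $B_0(x,1/8)$.
\end{enumerate}

The next lemma is a variant of \cite[Lemma 5.1]{LT} with no assumption on the injectivity radius.

\begin{lma}\label{l-ext}
There are $\alpha\in(0,1)$ and $\Gamma_0\ge1$, depending only on $n$, with the following property. Let $g$ be a \K metric and $u_0$ a smooth function on an open subset $U$ of $M$. Suppose $\bar B(x_0,\rho+\delta)\subset U$ is compact, and that $\cQ\le\delta^{-2}$ and $|\nabla\Rm|\le\delta^{-3}$ on it. Then \eqref{e-pair} has a solution on $B(x_0,\rho)\times[0,\alpha\delta^2]$ with initial data $(g,u_0)$ and $\cQ\le\Gamma_0\delta^{-2}$.
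\end{lma}

\begin{proof}
We may assume $\delta=1$. Write $B(s)=B(x_0,s)$, and let $f$ be the characteristic function of $B(\rho+\frac58)$. Let $\zeta(x)$ be the average of $f\circ\exp_x$ over a small ball of radius $1/c$ in $T_xU$, taken with a smooth radial weight and the pulled back volume. Near any point this is a convolution on a local cover whose injectivity radius is at least $1/c$. Hessian comparison therefore gives $|\nabla\zeta|+|\nabla^2\zeta|\le c$. Moreover $\zeta=1$ on $B(\rho+\frac12)$ and $\zeta=0$ outside $B(\rho+\frac34)$.

On the component of $\{\zeta>0\}$ containing $x_0$, let $h_0=\zeta^{-2}g$. The function $\log\zeta$ is proper there, and its gradient and Hessian are bounded by $c$ with respect to $h_0$. So $h_0$ is complete, and the formulas for a conformal change show that {\bf(E1)} applies with $K=c$. The Chern-Ricci flow preserves $d\omega$, so the resulting solution is a \KR flow $g(t)$ on $B(\rho+\frac12)$. By {\bf(E2)}, $|\Rm|\le c$ on $B(\rho+\frac14)$.

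Choose a smooth domain $\Omega\Subset B(\rho+\frac12)$ and $\chi\in C_c^\infty(\Omega)$, with $0\le\chi\le1$ and $\chi=1$ on $B(\rho+\frac14)$. Solve $\Box v=\chi\Delta u_0$ on $\Omega$ with zero initial and boundary data. Since $|\Delta_{g(t)}u_0|\le c$, we have $|v|\le c$. On $B(\rho+\frac14)$ the function $u=u_0+v$ solves the heat equation, and $|u-u_0(x)|\le c$ on $B(x,\frac14)$ for each $x\in B(\rho)$. The Bernstein estimates of Appendix \ref{a-evol} give $|\nabla u|+|\nabla^2u|\le c$ on $B(\rho)$.
\end{proof}

\section{a priori estimates on space-time cones}\label{s-est}

In this section $(M,g_0)$ is complete with $\BK\ge0$. Fix $x_0\in M$ and $r\ge1$, and put $\Gamma=4\Gamma_0$. For $0<t\le1$ let
$$
\delta(t)=\delta_r(t)=\frac{t^{3/4}}r,\qquad D(t)=rt^{1/4}.
$$
Then
\begin{equation}\label{e-delta}
D'=\frac1{4\delta},\qquad D\delta=t,\qquad \delta^2\le t,\qquad 0<\frac{\delta'}{\delta}\le\delta^{-2}.
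\end{equation}

To keep $\delta$ positive, we start the flow from $g_0$ at a time $t_0>0$. The symbols $d_0,B_0$ still refer to $g_0$. A \emph{local solution} is a smooth solution of \eqref{e-pair} on a relatively open subset of $M\times[t_0,S]$ containing $\{x_0\}\times[t_0,S]$, with $g(t_0)=g_0$. Distances are measured within the time slices.

\begin{defn}
For $\rho,b>0$ let $\varrho(t)=\rho+b(D(S)-D(t))$, and define the cone
$$
\cC_r(\rho,b,S)=\{(x,t):\ t_0\le t\le S,\ d_t(x_0,x)\le\varrho(t)\}.
$$
It is called \emph{controlled} if it is compact and $\cQ\le\Gamma\delta(t)^{-2}$ on it. Its \emph{weight} is
$$
w=\exp\frac{\hat d-\varrho(t)}{\delta(t)},\qquad \hat d=\sqrt{d_t(x_0,\cdot)^2+\delta(t)^2}.
$$
\end{defn}

On the cone we have
\begin{equation}\label{e-w}
w\le\exp\Big(1-\frac{\varrho(t)-d_t(x_0,\cdot)}{\delta(t)}\Big)\le e,
\end{equation}
and $w\ge1$ on the lateral boundary $\{d_t(x_0,\cdot)=\varrho(t)\}$.

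\begin{lma}\label{l-max}
Given $A\ge0$, there is $b_0(n,A)\geq 8$ such that the following hold on a controlled cone $\cC$ with $b\ge b_0$.
\begin{enumerate}
\item[(i)] If $(x,t)\in\cC$, then $(x,t')\in\cC$ for $t_0\le t'\le t$.
\item[(ii)] $\p_tw\ge\frac b8\delta^{-2}w$ and $\Box w\ge\frac b8\delta^{-2}w$.
\item[(iii)] Let $f$ be continuous on $\cC\cap\{t'\le t\le t''\}$. Suppose $f\le0$ at time $t'$, that $f\le H\delta^{-j}$ for some $H>0$ and $0\le j\le2$, and that $\Box f\le A\delta^{-2}f$ wherever $f>0$. Then $f\le H\delta^{-j}w$.
\end{enumerate}
\end{lma}

\begin{proof}
By \eqref{e-dist}, $\p_td_t\ge-c/\delta$, while $\varrho'=-b/(4\delta)$. So $d_t-\varrho(t)$ increases in $t$ at a fixed point of the cone, which gives (i).

By \eqref{e-dist} and $\delta'>0$, both $\p_t\hat d$ and $\Box\hat d$ are at least $-c/\delta$. Since $\log w\le1$, \eqref{e-delta} gives
$$
\p_t\log w\ge(\tfrac b4-c)\delta^{-2},\qquad \Box\log w\ge(\tfrac b4-c)\delta^{-2}.
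$$
Also $|\nabla\log w|\le\delta^{-1}$. This proves (ii).

If (iii) fails, then $f/(H\delta^{-j}w)$ has a maximum $\lambda>1$. It is attained after time $t'$ and away from the lateral boundary. At that point
$$
\Box f\ge\lambda H\,\Box(\delta^{-j}w)\ge(\tfrac b8-2)\delta^{-2}f,
$$
which is impossible if $b>8(A+2)$.
\end{proof}

For the initial value of $u$ we assume the following.
\begin{enumerate}
\item[{\bf(H$_r$)}] The function $\psi$ is smooth on $\bar B_0(x_0,8r)$, and satisfies $\ddb\psi\ge\Ric(\omega_0)$, $\psi\le9r$ and $\psi(x_0)\ge0$.
\end{enumerate}
For $y\in B_0(x_0,2r)$, the maximum of $\psi$ is at least $0$ on $\bar B_0(y,3r)$ and at most $9r$ on $\bar B_0(y,6r)$. Lemma \ref{l-three} with $k=0$ therefore gives
\begin{equation}\label{e-psi}
\sup_{B_0(y,s)}\psi\ge-cr\log\frac{3r}s\qquad(0<s\le3r).
\end{equation}

\begin{prop}\label{p-est}
There are $b,L,S_0>0$, depending only on $n$, with $2bS_0^{1/4}\le\frac1{10}$ and $LS_0^{3/4}\le\frac1{20}$, such that the following holds. Assume {\bf(H$_r$)}, $2t_0\le S\le S_0$, $\frac r2\le\rho\le r$, and $|\nabla\psi|\le t_0^{-1/2}$ on $B_0(x_0,2r)$. Let $(g,u)$ be a local solution with $u(t_0)=\psi$ for which $\cC=\cC_r(\rho,2b,S)$ is controlled, and let $w$ be the weight of $\cC$.
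\begin{enumerate}
\item[(i)] On $\cC$,
$$
\BK\ge-c\delta^{-2}w,\qquad g(t)\le cg_0,\qquad \psi+\log\frac{\omega_0^n}{\omega(t)^n}\le cr.
$$
If $|\Rm(g_0)|\le K$ on $B_0(x_0,2r)$, with $K>0$, then $|\Rm|\le2K+c\delta^{-2}w$ for $t-t_0\le1/(cK)$.
\item[(ii)] At time $S$ we have $\cQ\le\delta(S)^{-2}$ and $|\nabla\Rm|\le\delta(S)^{-3}$ on $B_S(x_0,\rho-L\delta(S))$.
\end{enumerate}
\end{prop}

\begin{proof}
We choose, in this order, a small $\e$, large $L$ and $\kappa$, a large $b\ge400\kappa$, and a small $S_0$. The constants $c$ do not depend on these choices. We take $b$ so large that Lemma \ref{l-max} applies to the inequalities below, both on $\cC$ and on the inner cone $\cC'=\cC_r(\rho,b,S)$. Let $w'$ be the weight of $\cC'$. By Lemma \ref{l-max}(i), all time slices of $\cC$ lie in $B_0(x_0,2r)$.

\medskip
\underline{Step 1}: \emph{proof of (i).} Let $\gamma=\ddb u-\Ric$. Let $\ell$ and $m$ be the negative parts of the bisectional curvature and of $\gamma$, as in Lemma \ref{l-ell}. They vanish at time $t_0$, are at most $c\delta^{-2}$, and satisfy $\Box(\ell+m)\le c\delta^{-2}(\ell+m)$. By Lemma \ref{l-max},
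\begin{equation}\label{e-ell}
\ell+m\le c\delta^{-2}w.
\end{equation}
In particular $\Ric$ and $\ddb u$ are bounded below by $-c\delta^{-2}w\,\omega$.

Put $F=\log(\omega_0^n/\omega^n)$, so that $\p_tF=R$ and $\p_t(u-F)=\tr\gamma$. We integrate in time at a fixed point, using $\delta^{-2}w\le\p_tw$. For $(x,t)\in\cC$ and $t'\le t$ this gives
\begin{equation}\label{e-mono}
g(x,t)\le e^{cw(x,t)}g(x,t'),\qquad u\ge\psi+F-c,\qquad u\ge\psi-c.
\end{equation}

Next consider $u-c_1w$ with $c_1=3\sqrt\Gamma$. It is a strict subsolution, so its maximum over $\cC$ lies on the initial slice or on the lateral boundary. Move from a lateral point towards $x_0$ along a minimizing geodesic. Initially $w$ decreases at rate at least $1/(2\delta)$, while $|\nabla u|\le\sqrt\Gamma/\delta$. So $u-c_1w$ increases, and the maximum lies on the initial slice. Hence
\begin{equation}\label{e-upper}
u\le cr\quad\text{on }\cC.
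\end{equation}

Finally, $\Box|\Rm|\le c_2|\Rm|^2$ with $c_2=c_2(n)$. Let $y'=c_2y^2$ and $y(t_0)=K$. Then $f=|\Rm|-y$ satisfies $\Box f\le c\delta^{-2}f$ where $f>0$. Applying Lemma \ref{l-max} for as long as $y\le2K$ completes the proof of (i).

\medskip
From now on $\delta$ and $D$ without an argument stand for $\delta(S)$ and $D(S)$. Put
$$
a=\frac D\delta=\frac S{\delta^2}=r^2S^{-1/2},\qquad E=\kappa D,\qquad t_1=\frac S4,\qquad t_2=\frac S2.
$$
Note that $a\ge S_0^{-1/2}$ is large, $\sqrt S\le E\le r$, and $\delta/3\le\delta(t)\le\delta$ on $[t_1,S]$. In Steps 2 and 3 we assume $t_1\ge t_0$ and fix $z$ with $(z,t_2)\in\cC'$.

\medskip
\underline{Step 2}: \emph{let $\nu=cr\log^2(1/S)$. For all $y,y'\in B_{t_1}(z,2E)$,}
\begin{equation}\label{e-mod}
|u(y,t_1)-u(y',t_1)|\le\nu\Big(1+\frac{d_{t_1}(y,y')}{\sqrt S}\Big).
\end{equation}

At time $t_2$ the radii of $\cC$ and $\cC'$ differ by $b(1-2^{-1/4})D\ge57E$. Let $Z=B_{t_2}(z,24E)$. By Lemma \ref{l-max} and \eqref{e-w}, the set $Z\times[t_0,t_2]$ lies in $\cC$, and $w\le e^{1-a}$ on it. By \eqref{e-mono}, $g(t)\le4g(t')$ on $Z$ for $t'\le t\le t_2$. Consequently $B_{t_1}(z,10E)\Subset Z$, and $B_0(y,2E)\subset B_{t_1}(y,4E)$.

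Let $\fM(s)$ be the maximum of $u(\cdot,t_1)$ on $\bar B_{t_1}(y,s)$. By \eqref{e-upper}, \eqref{e-mono} and \eqref{e-psi},
$$
\fM(8E)\le cr,\qquad \fM(4E)\ge-cr\log\frac{3r}{2E}-c\ge-cr\log\frac1S.
$$
Apply Lemma \ref{l-three} at time $t_1$ with $k=c\delta^{-2}e^{-a}$, $\Lambda=c/\delta$ and $\sigma=8E=8\kappa a\delta$. The correction term in that lemma is at most $c\kappa^3a^3e^{-a}\le1$. Comparing slopes with the slope on $[4E,8E]$, we get
$$
\fM(s)-\fM(s_1)\le cr\log\frac1S\,\log\frac s{s_1}\qquad(0<s_1\le s\le4E).
$$
Take $s_1=r\delta=S^{3/4}$. Since $|\nabla u|\le c/\delta$, we have $\fM(s_1)\le u(y,t_1)+cr$. Moreover
$$
\log\frac s{s_1}\le\frac14\log\frac1S+\frac s{\sqrt S}.
$$
Taking $s=\max\{s_1,d_{t_1}(y,y')\}$, and then exchanging $y$ and $y'$, proves \eqref{e-mod}.

\medskip
\underline{Step 3}: \emph{we have $|\nabla u|(z,t_2)\le\e/\delta$.}

On $B_{t_1}(z,2E)$ consider the function
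$$
y\mapsto\inf_{y'\in B_{t_1}(z,2E)}\big\{u(y',t_1)+\nu S^{-1/2}d_{t_1}(y,y')\big\}.
$$
It is $\nu S^{-1/2}$-Lipschitz, and by \eqref{e-mod} it is within $\nu$ of $u(\cdot,t_1)$. Choose a smooth domain $\Omega$ with $B_{t_1}(z,E)\Subset\Omega\Subset B_{t_1}(z,2E)$. Smoothing the function above gives $v_0\in C^\infty(\bar\Omega)$ with
$$
|\nabla v_0|\le2\nu S^{-1/2},\qquad |u(\cdot,t_1)-v_0|\le2\nu.
$$
Let $\chi\in C_c^\infty(\Omega)$ be a cutoff function equal to $1$ on $B_{t_1}(z,E)$. Let $v$ solve $\Box v=0$ on $\Omega\times[t_1,t_2]$, with zero boundary values and initial value $\chi\,(u(\cdot,t_1)-v_0)$. Then $|v|\le2\nu$.

On $B_{t_1}(z,E)$ the function $u-v$ has initial value $v_0$. By \eqref{e-mod} and $|\p_tu|\le c\delta^{-2}$, it satisfies
$$
|u-v-u(z,t_1)|\le c\nu ES^{-1/2}+ca.
$$
Lemma \ref{l-grad} applies with $K=9\Gamma\delta^{-2}$ once $\kappa\ge c$. We use its first estimate for $v$ and its second for $u-v-u(z,t_1)$, and obtain
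$$
|\nabla u|(z,t_2)\le\frac{c\nu}{\sqrt S}+\frac{ca}E\le\frac c\delta\Big(S^{1/4}\log^2\frac1S+\frac1\kappa\Big).
$$
This is at most $\e/\delta$ if $\kappa$ is large and $S_0$ is small.

\medskip
\underline{Step 4}: \emph{proof of (ii).} If $t_1\ge t_0$, then $|\nabla u|\le\e/\delta$ on the slice $t=t_2$ of $\cC'$, by Step 3. If $t_1<t_0$, the same bound holds on the slice $t=t_0$, because $t_0^{-1/2}\delta\le2S^{1/4}$. Since $\Box|\nabla u|\le0$ where $\nabla u\ne0$, Lemma \ref{l-max} gives in both cases
\begin{equation}\label{e-grad}
|\nabla u|\le\frac\e\delta+\frac{cw'}{\delta(t)}\quad\text{on }\cC'\cap\{t\ge t_2\}.
\end{equation}

Let $L=\log(1/\e)+c$, and let $x\in B_S(x_0,\rho-L\delta)$. By \eqref{e-dist}, we have $d_t(x_0,\cdot)\le\rho-\delta\log(1/\e)$ on the cylinder $B_S(x,2\delta)\times[S-2\delta^2,S]$. So $w,w'\le e\,\e$ there, by \eqref{e-w}. By \eqref{e-ell} and \eqref{e-grad}, on this cylinder
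$$
|\nabla u|\le c\e\delta^{-1},\qquad \ell+m\le c\e\delta^{-2}.
$$
The Bernstein estimate gives $|\nabla^2u|\le c\e\delta^{-2}$ on $B_S(x,\delta)\times[S-\delta^2,S]$. Hence $R=\Delta u-\tr\gamma\le c\e\delta^{-2}$ there.

A \K curvature tensor with $\BK\ge0$ has norm at most $c$ times its scalar curvature. Therefore $|\Rm|\le c(R+c\ell)\le c\e\delta^{-2}$ on the smaller cylinder. Shi's local estimate \cite[Theorem 13.1]{Ha} gives $|\nabla\Rm|(x,S)\le c\e\delta^{-3}$. Choosing $\e=\e(n)$ small proves (ii).
\end{proof}

\section{uniqueness of complete solutions}\label{s-unique}

The potential of a solution of \eqref{e-krf} is $\varphi=\int_0^t\log(\omega^n/\omega_0^n)\,dt'$. It satisfies
$$
\omega=\omega_0-t\Ric(\omega_0)+\ddb\varphi,\qquad \ddot\varphi=-R.
$$
In this section $g(t)$ is a complete solution on $M\times[0,S]$ with $\BK\ge0$, and $\wt g(t)$ is another solution with the same initial value. Their potentials are $\varphi$ and $\wt\varphi$. As in \cite{HP1}, we bound the potential from above and below separately.

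Put $q_y=d_S(y,\cdot)^2$. By complex Hessian comparison \cite{LW} and $g(S)\le g(t)$, there is $c_0=c_0(n)$ such that
\begin{equation}\label{e-q}
\ddb q_y\le c_0\,\omega(t),\qquad |\nabla q_y|_{g(t)}^2\le4q_y\qquad(0\le t\le S).
\end{equation}

\begin{lma}\label{l-maximal}
We have $\wt\varphi\le\varphi$. In particular, two complete solutions with $\BK\ge0$ and the same initial value coincide.
\end{lma}

\begin{proof}
Let $f=\wt\varphi-\varphi$, so that $\p_tf=\log\big((\omega+\ddb f)^n/\omega^n\big)$. Fix $y$ and $\e>0$. On $\{q_y<\Lambda\}$ put
$$
\sigma=q_y/\Lambda,\qquad G=\e-2n\log(1-\sigma).
$$
By \eqref{e-q}, $\ddb G\le c\Lambda^{-1}(1-\sigma)^{-2}\omega(t)$. If $f-tG$ is positive somewhere, it attains a positive maximum at a point with $t>0$. There
$$
G\le\p_tf\le n\log\Big(1+\frac{cS}{\Lambda(1-\sigma)^2}\Big)\le n\log\Big(1+\frac{cS}\Lambda\Big)-2n\log(1-\sigma).
$$
This is impossible for large $\Lambda$. Hence $f(y,t)\le\e t$, and we let $\e\to0$.
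\end{proof}

\begin{prop}\label{p-unique}
If $g(t)$ satisfies the estimates of Theorem \ref{t-main}(ii) and $\wt g(t)$ is complete, then $\wt g(t)=g(t)$ on $[0,S]$.
\end{prop}

\begin{proof}
The hypotheses persist if the initial time is moved to any time before $S$ at which the solutions agree. So it suffices to show $\varphi\le\wt\varphi$ on some interval $[0,\tau_0]$.

Let $q=q_{x_0}$ and $\e=1/(4c_0)$. The estimates in (ii) give $\int_0^\tau tR\,dt\le C\sqrt\tau\,(1+q)$. So there is $\tau_0>0$ such that
\begin{equation}\label{e-tR}
\varphi(\tau)-\tau\dot\varphi(\tau)=\int_0^\tau tR\,dt\le\e(1+q)\qquad(0<\tau\le\tau_0).
\end{equation}
Fix such a $\tau$, and for $0\le t\le\tau$ put
$$
V=\varphi(\tau)-\wt\varphi(t)-(\tau-t)\p_t\wt\varphi(t)-\e(1+q).
$$
Since $R\ge0$, we have $\varphi\le0$, and so $V\le0$ at $t=0$. Let $\wt\Box$ be the heat operator of $\wt g$. A direct computation and \eqref{e-q} give
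$$
\wt\Box V=n-\tr_{\wt\omega(t)}\omega(\tau)+\e\wt\Delta q\le n-\tfrac34\tr_{\wt\omega(t)}\omega(\tau).
$$

By Chen \cite[Corollary 2.3]{Ch}, every complete Ricci flow preserves nonnegative scalar curvature. Hence $\wt\varphi$ is concave in $t$, and $\wt\varphi\ge t\p_t\wt\varphi$. With \eqref{e-tR} this gives $V\le\tau\log(\omega(\tau)^n/\wt\omega(t)^n)$. By the arithmetic-geometric mean inequality,
$$
\wt\Box V\le n-\tfrac{3n}4e^{V/(n\tau)}.
$$
Thus $V_1=V-n\tau$ satisfies $\wt\Box V_1\le-V_1^2/(2n\tau^2)$ wherever it is positive.

We localize as in \cite{Ch}. By \eqref{e-dist} and the remark after it, $\wt\Box\wt d_t(x_0,\cdot)\ge-A$ where $\wt d_t\ge1$, for some constant $A$. Let $\phi=\eta((\wt d_t+At)/\Lambda)^2$, where $\eta$ is a nonincreasing cutoff function equal to $1$ near $0$ and $\Lambda$ is large. At a positive maximum of $\phi V_1$ we get $\phi V_1\le C\Lambda^{-2}$. Letting $\Lambda\to\infty$ gives $V_1\le0$. Taking $t=\tau$, we conclude that
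$$
f:=\varphi-\wt\varphi\le\e(1+q)+n\tau_0\quad\text{on }M\times[0,\tau_0].
$$

Suppose now that $0<\lambda\le2\e$, and that $f-\lambda q_y\to-\infty$ at infinity, uniformly in $t$. Let $A'>2nc_0\lambda$. If $f-\lambda q_y-A't$ had its maximum at a positive time, then at that point $\wt\omega=\omega-\ddb f\ge(1-c_0\lambda)\omega$. This would give
$$
A'\le\p_tf\le-n\log(1-c_0\lambda)\le2nc_0\lambda,
$$
a contradiction. Hence $f(y,t)\le2nc_0\lambda t$.

The argument applies to $\lambda=2\e$ and every $y$, so $f$ is bounded above. It then applies to every small $\lambda$, so $f\le0$.
\end{proof}

\section{existence of \KR flow}\label{s-exist}

We first treat manifolds which carry enough holomorphic $n$-forms.

\begin{prop}\label{p-exist}
Let $(M^n,g_0)$ be a complete noncompact \K manifold with $\BK\ge0$. Suppose the holomorphic $n$-forms on $M$ have no common zero, and that one of them, $\theta\not\equiv0$, satisfies
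\begin{equation}\label{e-theta}
\log|\theta|_{g_0}^2\le d_0(x_0,\cdot)+C.
\end{equation}
Then \eqref{e-krf} has a solution on $M\times[0,\infty)$ satisfying (i) and (ii) of Theorem \ref{t-main}.
\end{prop}

\begin{proof}
We may assume $|\theta|_{g_0}(x_0)=1$. Choose $r_0\ge1$ with $\log(1+|\theta|_{g_0}^2)\le d_0(x_0,\cdot)+r_0$. Fix $\bar r=2^jr_0$. Choose finitely many holomorphic $n$-forms $\theta_i$ with $0<\sum|\theta_i|_{g_0}^2\le1$ on $\bar B_0(x_0,8\bar r)$, and put
$$
\psi=\log\Big(|\theta|_{g_0}^2+\sum_i|\theta_i|_{g_0}^2\Big).
$$
Then {\bf(H$_r$)} holds for every $r\in[r_0,\bar r]$. Let $b,L,S_0$ be as in Proposition \ref{p-est}. We will decrease $S_0$ once more, depending only on $n$.

\medskip
\underline{Step 1}: \emph{a local solution up to time $S_0$.} Apply Lemma \ref{l-ext} to $(g_0,\psi)$ at a sufficiently small scale. For any small enough $t_0\le\min\{\frac18,\frac12S_0\}$ we obtain a solution on $B_0(x_0,3\bar r)\times[t_0,2t_0]$ with
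\begin{equation}\label{e-start}
\cQ\le t_0^{-1}\le\delta_r(t)^{-2}\qquad\text{for all }r\ge1.
\end{equation}
In particular $|\nabla\psi|\le t_0^{-1/2}$. By \eqref{e-dist}, the cone $\cC_{\bar r}(\bar r,2b,2t_0)$ is controlled.

In this step $\delta$ and $D$ are taken with $r=\bar r$. Put $t_1=2t_0$, $\rho_1=\bar r$ and $\delta_k=\delta(t_k)$. Until $t_k$ reaches $S_0$, define
$$
t_{k+1}=\min\{t_k+\alpha\delta_k^2,S_0\},\qquad \rho_{k+1}=\rho_k-(L+2+b)\delta_k.
$$
There are finitely many steps, and $t_{k+1}\le2t_k$. In every step except possibly the last,
$$
\alpha\delta_k=\frac{t_{k+1}-t_k}{\delta_k}\le2\int_{t_k}^{t_{k+1}}\frac{dt}{\delta}.
$$
So $\sum\delta_k\le c\bar rS_0^{1/4}$. We decrease $S_0$ so that $\rho_k\ge\frac34\bar r$ for all $k$.

Suppose we have a local solution up to time $t_k$ for which $\cC_{\bar r}(\rho_k,2b,t_k)$ is controlled. By Proposition \ref{p-est}(ii) and Lemma \ref{l-ext}, it extends to
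$$
U_k\times[t_k,t_{k+1}],\qquad U_k=B_{t_k}(x_0,\rho_k-(L+1)\delta_k),
$$
with $\cQ\le\Gamma_0\delta_k^{-2}\le\Gamma\delta(t)^{-2}$. The extension is smooth across $t_k$, since the equations determine all time derivatives from spatial ones.

The radius of the new cone $\cC_{\bar r}(\rho_{k+1},2b,t_{k+1})$ at time $t_k$ is
$$
\rho_{k+1}+2b(D(t_{k+1})-D(t_k))\le\rho_{k+1}+b\delta_k=\rho_k-(L+2)\delta_k.
$$
So for $t\le t_k$ the new cone lies in the old one. For $t\ge t_k$, \eqref{e-dist} shows that its slices stay in the compact set $\bar B_{t_k}(x_0,\rho_k-(L+2)\delta_k)\subset U_k$. Hence it is controlled. By induction we obtain a local solution for which $\cC_{\bar r}(\frac34\bar r,2b,S_0)$ is controlled.

\medskip
\underline{Step 2}: \emph{estimates independent of $\bar r$.} Write $\cC_r=\cC_r(\frac34r,2b,S_0)$. We claim that $\cC_r$ is controlled for every $r=2^ir_0\le\bar r$.

Suppose this holds for some $r\ge r_0$. Proposition \ref{p-est}(ii), applied with each final time in $[2t_0,S_0]$, together with \eqref{e-start}, gives
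$$
\cQ\le\delta_r(t)^{-2}=4\delta_{r/2}(t)^{-2}\quad\text{on }B_t(x_0,\tfrac7{10}r),\quad t_0\le t\le S_0.
$$
The slices of $\cC_{r/2}$ have radius less than $r/2$, and $\Gamma\ge4$. So $\cC_{r/2}$ is controlled, and the claim follows by downward induction.

Now apply Proposition \ref{p-est}(i) and Lemma \ref{l-max}(i) to $\cC_r$. They give
\begin{equation}\label{e-balls}
B_0(x_0,r/c)\subset B_t(x_0,r/2)\subset B_0(x_0,r).
\end{equation}
By \eqref{e-w}, on $B_t(x_0,r/2)$ we have $\delta_r^{-2}w\le\delta_r^{-2}e^{1-r/(4\delta_r)}\le cr^{-2}$. Hence on this ball
\begin{equation}\label{e-loc}
|\Rm|\le\Gamma r^2t^{-3/2},\qquad \BK\ge-cr^{-2},\qquad \log|\theta|^2_{g(t)}\le cr.
\end{equation}
The last inequality uses $\log|\theta|^2_{g(t)}\le\psi+\log(\omega_0^n/\omega(t)^n)$. The final assertion of Proposition \ref{p-est}(i) bounds the curvature near time $t_0$, and \eqref{e-loc} bounds it afterwards. So $|\Rm|$ is bounded on $B_0(x_0,r/c)\times[t_0,S_0]$, independently of $\bar r$.

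\medskip
\underline{Step 3}: \emph{the limit.} Translate time by $t_0$ and let $\bar r\to\infty$. By Shi's local estimates, in the form valid up to the initial time \cite[Theorem 14.16]{Chow}, a subsequence converges smoothly on compact subsets of $M\times[0,S_0/2]$ to a solution $g(t)$ of \eqref{e-krf}.

The second inclusion in \eqref{e-balls} and the estimates \eqref{e-loc} pass to the limit for every $r=2^ir_0$. Letting $r\to\infty$ shows that $g(t)$ is complete with $\BK\ge0$. In particular $d_t\le d_0$. Choosing $r$ comparable to $r_0+d_t(x_0,x)$ gives Theorem \ref{t-main}(ii) on $(0,S_0/2]$, and also
$$
\log|\theta|^2_{g(t)}\le C(1+d_t(x_0,\cdot)).
$$

\medskip
\underline{Step 4}: \emph{long time existence.} Away from the zeros of $\theta$ we have $\Box\log|\theta|_{g(t)}^2=R-R=0$. Let $h=(1+d_t(x_0,\cdot)^2)^{1/2}$. By \eqref{e-dist} and the remark after it, $\Box h\ge-A$ on $M\times[0,S_0/2]$ for some $A\geq0$. Hence $\Box h^2\ge-(2A+1)h^2$. For $\e>0$, the function
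$$
\log|\theta|^2_{g(t)}-h-At-\e e^{(2A+2)t}h^2
$$
is a strict subsolution which tends to $-\infty$ at infinity. Its maximum is therefore attained at $t=0$. Letting $\e\to0$ gives
$$
\log|\theta|^2_{g(t)}\le d_t(x_0,\cdot)+C'.
$$

So each $g(t)$ satisfies \eqref{e-theta} with the same coefficient $1$. Since $S_0$ depends only on $n$, we can restart the construction at the times $kS_0/4$, $k=1,2,\dots$. By Lemma \ref{l-maximal} the solutions agree on the overlaps. They form a solution on $[0,\infty)$, and the overlaps show that (ii) holds on every finite time interval.
\end{proof}

\begin{lma}\label{l-forms}
Let $X$ be a Riemannian product of a flat $\C^k$ and simply connected irreducible complete noncompact \K manifolds with $\BK\ge0$. After multiplying its metric by a constant, $X$ satisfies the hypotheses of Proposition \ref{p-exist}.
\end{lma}

\begin{proof}
The argument is due to Chen-Zhu \cite{CZ} and Ni-Tam \cite{NT}. On an irreducible factor let $\beta$ be the Busemann function of a ray. It is Lipschitz, and it is plurisubharmonic by Wu \cite{Wu}. Let $\beta_t$ be the solution of the heat equation of the fixed metric with initial value $\beta$. By \cite[Theorem 3.1]{NT}, for all small $t>0$ the function $\beta_t$ is smooth and plurisubharmonic, and the kernel of $\ddb\beta_t$ is a parallel distribution.

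Suppose $\beta_t$ were pluriharmonic for all small $t$. Then $\beta$ would be harmonic with $|\nabla\beta|=1$, and Bochner's formula would make $\nabla\beta$ parallel. This contradicts irreducibility. So some $\beta_t$ is strictly plurisubharmonic, and it has linear growth. Adding these functions and $(1+|z|^2)^{1/2}$ on $\C^k$, we get a smooth strictly plurisubharmonic function $\phi\le C(1+d)$ on $X$, where $d=d(x_0,\cdot)$.

Let $n=\dim X$ and $p\in X$. Take coordinates $z$ centered at $p$ and a cutoff function $\chi$ equal to $1$ near $p$. For large $A$, the weight $\Phi=A\phi+n\chi\log|z|^2$ satisfies $\ddb\Phi\ge\ddb\phi$. The $L^2$ estimate for $(n,1)$-forms on complete \K manifolds \cite[Th\'eor\`eme 5.1]{De} gives an $(n,0)$-form $v$ with
$$
\bar\p v=\bar\p(\chi\,dz^1\wedge\dots\wedge dz^n),\qquad \int_X|v|^2e^{-\Phi}<\infty.
$$
Then $v(p)=0$. So $\theta=\chi\,dz^1\wedge\dots\wedge dz^n-v$ is holomorphic, $\theta(p)\ne0$, and $\int_X|\theta|^2e^{-A\phi}<\infty$.

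Since $\Ric\ge0$, the function $|\theta|^2$ is subharmonic. Apply the mean value inequality \cite{LS} on the ball $B(x,1+d(x))$, which contains $B(x_0,1)$. It gives $\log|\theta|^2\le C(1+d)$. Rescaling the metric makes the coefficient of $d$ equal to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
By de Rham's theorem, the universal cover is a product $\wt M=N\times X$. Here $N=\prod N_i$ is the product of the compact irreducible factors, and $X$ is as in Lemma \ref{l-forms}. By Proposition \ref{p-exist}, $X$ carries a solution on $[0,\infty)$ satisfying (i) and (ii).

By Mok \cite{Mok}, each $N_i$ is biholomorphic to an irreducible Hermitian symmetric space of compact type. So $b_2(N_i)=1$, $N_i$ contains a rational curve, and $[\omega_0]=\lambda_i[\Ric(\omega_0)]$ on $N_i$ for some $\lambda_i>0$. The flow on $N_i$ exists on $[0,\lambda_i)$ by Cao \cite{Cao}, and it has $\BK\ge0$ by \cite{Mok}.

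Every rational curve in $M$ lifts to $\wt M$. The lift is constant in $X$, because $X$ has a strictly plurisubharmonic function. It follows that $S_*=\min_i\lambda_i$, and that the infimum defining $S_*$ is attained. If $N$ is a point, then $S_*=\infty$.

The product flow on $\wt M\times[0,S_*)$ satisfies (i) and (ii). By Lemma \ref{l-maximal} it is invariant under deck transformations, so it descends to $M$. The two estimates in (ii) descend as well: choose the lift of $x$ nearest to a fixed lift of $x_0$, with respect to $g_0$ and to $g(t)$ respectively.

Finally, for any solution on $M\times[0,S]$ and any rational curve $f$,
$$
0<\int f^*\wt\omega(S)=\int f^*\omega_0-S\int f^*\Ric(\omega_0).
$$
So $S<S_*$. The rest of (iii) is Proposition \ref{p-unique}.
\end{proof}

\section{uniformization}\label{s-unif}

\begin{proof}[Proof of Corollary \ref{c-pos}]
We follow Gu's proof \cite{Gu} of Mok's theorem. For small $t$ the metric $g(t)$ is irreducible. Otherwise, nontrivial parallel orthogonal projections of metrics $g(t_i)$, with $t_i\to0$, would subconverge to one for $g_0$.

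Fix such a $t>0$. Then $g(t)$ is not flat, so $R\not\equiv0$ because $\BK\ge0$. It is not symmetric, for then it would be Einstein with positive constant and $M$ would be compact. By Berger's theorem, its holonomy group is $U(n)$.

We now use the strong maximum principle of Brendle-Schoen, in the form given in \cite{Gu} and \cite[Appendix]{Wi}. It is local and needs no curvature bound. It states that along a \KR flow with $\BK\ge0$, at any positive time, the set of pairs of unit vectors with $R(X,\bar X,Y,\bar Y)=0$ is invariant under parallel transport.

If this set were nonempty, it would contain a $U(n)$-orbit at every point. The average of $R(X,\bar X,Y,\bar Y)$ over such an orbit is a positive multiple of the scalar curvature. This would give $R\equiv0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-unif}]
Write $\wt M=N\times X$ as above. By Corollary \ref{c-pos} and {\bf(Y)}, each irreducible factor of $X$ is biholomorphic to a complex Euclidean space. This proves (i).

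Suppose $\Ric>0$ at a point, so that $X$ has no flat factor. A deck transformation $\sigma$ has the form $(\sigma_N,\sigma_X)$. If $\sigma$ had prime order, then $\sigma_X$ would have a fixed point by Smith's theorem, as $X$ is contractible. Also $\sigma_N$ would have one by the holomorphic Lefschetz formula, as $H^{0,q}(N)=0$ for $q>0$. Since the deck group acts freely, it is torsion free.

Suppose $\sigma\ne1$. After passing to a power, $\sigma$ preserves every irreducible factor. On some noncompact factor $Y$, it generates a group $G$ of isometries which is not precompact. A cyclic subgroup of a locally compact group is either precompact or infinite and discrete. So $G\cong\mathbb Z$ acts properly, and hence freely, on $Y$.

By Lemma \ref{l-maximal}, $G$ preserves the flow on $Y$. By Corollary \ref{c-pos}, $Y/G$ then has a complete \K metric with positive bisectional curvature, while $\pi_1(Y/G)=\mathbb Z$. This contradicts {\bf(Y)} if $Y/G$ is noncompact, and Myers' theorem if it is compact. So $M$ is simply connected.

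If the bisectional curvature is positive at a point, then $M$ has only one factor. That factor is noncompact, so $M\cong\C^n$.
\end{proof}

\appendix
\section{evolution inequalities}\label{a-evol}

Let $(g,u)$ solve \eqref{e-pair}. Suppose $\bar B_t(z,\rho)$ is compact and $|\Rm|\le K$ on it. On this ball, by Hamilton \cite[\S17]{Ha} and Perelman \cite[Lemma 8.3]{Pe},
\begin{equation}\label{e-dist}
\p_td_t(z,\cdot)\ge-c\sqrt K,\qquad \Box d_t(z,\cdot)\ge-c\big(\sqrt K+d_t(z,\cdot)^{-1}\big).
\end{equation}
For the second inequality the curvature bound is needed only on $B_t(z,K^{-1/2})$. We also have
$$
\Box u^2=-|\nabla u|^2,\qquad \Box|\nabla u|^2=-|\nabla^2u|^2,
$$
$$
\Box|\nabla^2u|^2\le-|\nabla^3u|^2+c|\Rm||\nabla^2u|^2 .
$$

These formulas give the standard Bernstein estimates. On a cylinder of radius $\delta$ and length at most $c\delta^2$ on which $|\Rm|\le c\delta^{-2}$, we have $|\nabla u|\le c\delta^{-1}\sup|u|$ and $|\nabla^2u|\le c\delta^{-1}\sup|\nabla u|$ at points whose parabolic distance from the parabolic boundary is at least $\delta/c$. The estimates hold up to the initial time if the initial bounds for $|\nabla u|$ and $|\nabla^2u|$, respectively, are added to the right sides. We also need a version on long time intervals.

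\begin{lma}\label{l-grad}
Let $\Omega=B_{t_1}(z,E)$ be precompact, and let $|\Rm|\le K$ on $\Omega\times[t_1,t_2]$. Put $\tau=t_2-t_1$, and suppose $E\ge c(\sqrt K\tau+\sqrt\tau)$ for a suitable $c$. If $\Box f=0$ and $|f|\le H$ on $\Omega\times[t_1,t_2]$, then
$$
|\nabla f|(z,t_2)\le\frac{cH}{\sqrt\tau},\qquad |\nabla f|(z,t_2)\le\sup_\Omega|\nabla f|(\cdot,t_1)+\frac{cH}E.
$$
\end{lma}

\begin{proof}
Let $\eta$ be a nonincreasing cutoff function, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Put
$$
\phi=\eta\Big(\frac{d_t(z,\cdot)+c\sqrt K(t-t_1)}{E}\Big).
$$
By \eqref{e-dist}, $\phi$ is supported in $\Omega$, and $\Box\phi\le cE^{-2}$ and $|\nabla\phi|\le cE^{-1}$. Also $\phi(z,t_2)=1$. It follows that $\Box(\phi^2|\nabla f|^2)\le cE^{-2}|\nabla f|^2$. Thus
$$
(t-t_1)\phi^2|\nabla f|^2+cf^2\qquad\text{and}\qquad \phi^2|\nabla f|^2+cE^{-2}f^2
$$
are subsolutions, and the maximum principle gives both estimates.
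\end{proof}

Let $\mathcal B_{i\bar jk\bar l}=g_{i\bar j}g_{k\bar l}+g_{i\bar l}g_{k\bar j}$ and $\gamma=\ddb u-\Ric$. The following computations are standard; compare \cite{BCW} and \cite{NT}.

\begin{lma}\label{l-ell}
Let $\ell$ and $m$ be the smallest nonnegative functions such that $\Rm+\ell\mathcal B$ has nonnegative bisectional curvature and $\gamma+m\omega\ge0$. Then
$$
\Box\ell\le c|\Rm|\ell,\qquad \Box m\le c|\Rm|m+c|\gamma|\ell.
$$
\end{lma}

\begin{proof}
Where $\ell$ or $m$ vanishes, the zero function is a barrier. Elsewhere we work in evolving unitary frames and extend vectors by parallel transport.

We have $\Box\Rm=Q(\Rm)$ with $Q$ quadratic. Let $(X,Y)$ be a null pair of unit vectors for $\Rm+\ell\mathcal B$. Mok's null vector condition \cite{Mok} says that $Q(\Rm+\ell\mathcal B)(X,\bar X,Y,\bar Y)\ge0$. Since $\ell\le c|\Rm|$, it follows that $Q(\Rm)(X,\bar X,Y,\bar Y)\ge-c|\Rm|\ell$. This gives the first inequality.

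Both $\ddb u$ and $\Ric$ solve the Lichnerowicz heat equation, so $\Box\gamma_{i\bar j}=R_{i\bar jk\bar l}\gamma_{l\bar k}$. Diagonalize $\gamma$ with eigenvalues $\gamma_k\ge\gamma_1=-m$. Then
$$
\Box m\le-\sum_kR_{1\bar1k\bar k}(\gamma_k+m)+mR_{1\bar1}\le c|\gamma|\ell+c|\Rm|m.\qedhere
$$
\end{proof}

\section{a three circle lemma}

For $k=0$ the following is Liu's three circle theorem \cite{Liu1} for plurisubharmonic functions. The proof is his, with the error terms retained.

\begin{lma}\label{l-three}
Let $\bar B(y,\sigma)$ be a compact ball in a \K manifold, and let $f$ be smooth on it. Suppose $\BK\ge-k$, $\ddb f\ge-k\omega$ and $|\nabla f|\le\Lambda$ on the ball, where $k\ge0$. Let $\fM(s)=\max_{\bar B(y,s)}f$. Then, for a suitable $c$,
$$
\fM(s)+ck(1+\sigma\Lambda)s^2
$$
is a convex function of $\log s$ on $(0,\sigma]$.
\end{lma}

\begin{proof}
Suppose $\mu>0$ and $\fM+\mu s^2$ is not convex in $\log s$. It suffices to show that $\mu\le ck(1+\sigma\Lambda)$. There is a function $\chi(s)=\lambda\log s-\mu s^2$ such that $\fM-\chi$ has a local maximum at some $s\in(0,\sigma)$. Since $\fM$ is nondecreasing and $\chi''+\chi'/s=-4\mu<0$, we must have $\chi'(s)>0$.

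Choose $x\in\bar B(y,s)$ with $f(x)=\fM(s)$. Then $d(y,x)=s$, for otherwise $\fM$ would be constant just to the left of $s$. Hence $f-\chi(d(y,\cdot))$ has a local maximum at $x$, and $\chi'(s)\le\Lambda$.

Let $v$ be the unit tangent at $x$ of a minimizing geodesic from $y$. We have $d(y,\exp_x\tau v)\le s+\tau$. The second variation formula, applied to the parallel field $Jv$ scaled linearly along the geodesic, gives
$$
d(y,\exp_x\tau Jv)\le s+\tfrac12\big(s^{-1}+cks\big)\tau^2+o(\tau^2).
$$
Therefore
$$
-ck\le\nabla^2f(v,v)+\nabla^2f(Jv,Jv)\le\chi''+\frac{\chi'}s+cks\chi'\le-4\mu+ck\sigma\Lambda.\qedhere
$$
\end{proof}

\end{document}
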